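\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title[Liouville theorem and existence]{Liouville theorem and existence for closed ancient solutions of the flows by powers of the Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ancient solutions of the parabolic Monge-Amp\`ere equation $(-h_t)^p\det(\nabla^2h+hI)=1$ on $\Sp^n$ for all $n\ge1$ and $0<p<2$. These are the closed convex ancient flows by the power $\alpha=1/p>1/2$ of the Gauss curvature. No symmetry, regularity or growth condition is imposed. Every solution sweeps out a product $\R^k\times\Omega$ with $\Omega$ a convex body, and every such product carries exactly one solution up to translation. For $\alpha>1$ the only classical solutions are shrinking spheres. The classification extends to all $\alpha>1/(n+2)$ if the $\lfloor1/\alpha\rfloor$ longest axes of the solution stay comparable, and this number of axes is optimal.

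\medskip
\noindent\textbf{Keywords:} parabolic Monge-Amp\`ere equation, Gauss curvature flow, ancient solution, Liouville theorem.

\medskip
\noindent\textbf{Mathematics Subject Classification:} 35K96, 35B53, 53E10.
\end{abstract}
\maketitle

\section{introduction}

The subject of this paper is the classification of ancient solutions to the parabolic Monge-Amp\`ere equation
\begin{equation}\label{eq}
(-h_t)^p\det\left(\nabla^2h+hI\right)=1\quad\text{on}\quad\Sp^n\times(-\infty,0),
\end{equation}
where $p>0$ and $h(\cdot,t)$ is the support function of a convex body $K_t\subset\R^{n+1}$, that is, of a compact convex set with interior. The equation says that $\partial K_t$ moves inward with speed equal to the power $\alpha=1/p$ of its Gauss curvature. A solution is \emph{classical} if $h$ is smooth and $\nabla^2h+hI>0$. In general, a \emph{solution} is a family of convex bodies that obeys the inclusion principle, from inside and from outside, against all classical solutions \cite{a00,ccd}. It may have flat sides. Ancient solutions are always continued up to their extinction time, which we take to be $t=0$.

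For $u(x,t)=h((x,-1),t)$, equation \eqref{eq} reads
\[
(-u_t)^p\det D_x^2u=(1+|x|^2)^{-\frac{n+2-p}{2}}.
\]
When $p=1$ this is Krylov's equation \cite{k76}, in the form in which it governs Firey's model of worn stones \cite{f74,t85}. Liouville theorems for Krylov's equation on $\R^n$ were proved by Guti\'errez-Huang \cite{gh98} for constant data, and by Zhang-Bao \cite{zb18} and Yan-Bao \cite{yb} for periodic data. They assume that $-u_t$ lies between two positive constants. For \eqref{eq} such an assumption would exclude even the shrinking sphere, and we make none.

Let $a_1(K)\ge\dots\ge a_{n+1}(K)$ be the semi-axes of the John ellipsoid of $K-K$. We say that an ancient solution \emph{sweeps out} the closure of $\bigcup_tK_t$. Our main result is the following.

\begin{theorem}\label{liouville}
Let $n\ge1$, $0<p<n+2$, and let $K_t$ be an ancient solution of \eqref{eq}. If $p\ge2$, assume in addition that
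\begin{equation}\label{axes}
\liminf_{t\to-\infty}\frac{a_{\lfloor p\rfloor}(K_t)}{a_1(K_t)}>0.
\end{equation}
Then, after a rotation, $K_t$ sweeps out $\R^k\times\Omega$, where $1\le k\le n+1$, $k>p-1$, and $\Omega$ is a convex body in $\R^{n+1-k}$. As $t\to-\infty$,
\begin{equation}\label{asymp}
\left\{(|t|^{-\beta}x,y):(x,y)\in K_t\right\}\to B^k_{r_1}\times\Omega
\end{equation}
in the Hausdorff distance, where
\begin{equation}\label{constants}
\beta=\frac{p}{p+k-1},\qquad|\Omega|\,\beta^pr_1^{p+k-1}=c_0:=\int_{\R^{n+1-k}}(1+|\zeta|^2)^{-\frac{n+2-p}2}d\zeta .
\end{equation}
Two such solutions that sweep out the same set differ by a translation along $\R^k$.
\end{theorem}

\begin{remark}
For $\alpha>1/2$ the theorem applies to every closed convex ancient solution. In particular, a solution is either a shrinking sphere or confined to a slab. It is also rotationally symmetric in the $\R^k$ factor, whatever the shape of $\Omega$.
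\end{remark}

\begin{cor}\label{classical}
If $0<p<1$, every classical ancient solution of \eqref{eq} is a shrinking sphere. If $1\le p<2$, every classical ancient solution is a shrinking sphere or sweeps out a cylinder $\R\times\Omega$ with $\Omega$ bounded.
\end{cor}

For curves, the closed convex ancient solutions were classified by Daskalopoulos-Hamilton-\v{S}e\v{s}um \cite{dhs} when $\alpha=1$, and by Bourni et al.\ \cite{bc} when $2/3<\alpha<1$. Loftin-Tsui \cite{lt} settled the affine invariant power $\alpha=1/(n+2)$ in all dimensions. The closest result to ours is that of Choi-Choi-Daskalopoulos \cite{ccd}. For $\alpha=1$ they proved existence and uniqueness of a closed ancient solution asymptotic to a given cylinder $\R\times\Omega$, where $\Omega$ is bounded with $C^{1,1}$ boundary. Their proof uses that the volume is a linear function of time, which is special to $\alpha=1$.

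Our second result shows that all the sets in Theorem \ref{liouville} occur.

\begin{theorem}\label{existence}
Let $1\le k\le n+1$ and $0<p<k+1$. For every convex body $\Omega\subset\R^{n+1-k}$ there is an ancient solution of \eqref{eq} that sweeps out $\R^k\times\Omega$ and, if $p\ge2$, satisfies \eqref{axes}.
\end{theorem}

\begin{remark}\label{sharp}
Condition \eqref{axes} cannot be weakened. For every $2\le p<n+2$ there is an ancient solution whose $\lfloor p\rfloor-1$ longest axes stay comparable and which is not on the list of Theorem \ref{liouville}; see Section \ref{last}. So within the range $\alpha>1/(n+2)$ the list is complete exactly when $\alpha>1/2$. We do not classify the solutions that violate \eqref{axes}.
\end{remark}

Some cases of Theorem \ref{existence} were known. Besides the ovals of \cite{ccd} and the planar solutions of \cite{bc}, Choi-Choi-Noh \cite{ccn} constructed a rotationally symmetric pancake with flat sides for $\alpha=1$, and solutions in a round cylinder for $\alpha>1/2$. Translating solutions in cylinders go back to Urbas \cite{u98}.

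The plan of the paper is as follows. Section \ref{thin} shows that the cross sections of a thin body hardly move. Section \ref{exist} proves Theorem \ref{existence}. Section \ref{infinity} establishes \eqref{asymp}. It adapts Caffarelli's localization argument \cite{c90a}, Aleksandrov reflection \cite{cg}, and the entropy of \cite{f74,gn,agn}, and it relies on the classification of shrinkers by Brendle-Choi-Daskalopoulos \cite{bcd}. Section \ref{unique} proves uniqueness. Its main step is an estimate for the linearized flow that remains uniform while the bodies collapse. We treat the collapse as a homogenization problem, using a corrector in the manner of \cite{e89,cl04,yb}. Section \ref{last} proves Corollary \ref{classical} and Remark \ref{sharp}.

We use the backward time $s=-t$ and from now on write $K_s$ and $h(\nu,s)$. Thus the flow runs in the direction of decreasing $s$. Put
\[
N=n+1,\quad m=N-k,\quad q=N+1-p,\quad\kappa=1+\frac np,\quad\vartheta=\frac n{n+p}.
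\]
Points and normals are written $(x,y)$ and $\nu=(\nu_x,\nu_y)$ in $\R^k\times\R^m$. We set $\pi(x,y)=x$ and $K^x=\{y:(x,y)\in K\}$. If $m=0$, then $\Omega$ is a point and $|\Omega|=c_0=1$. The sphere $\Sp^0$ carries the counting measure. Balls $B^k_r$ are closed and centered at $0$, and $d_H$ is the Hausdorff distance. We write
\[
F=h_s,\qquad A[h]=\nabla^2h+hI,\qquad f_h=\det A[h],\qquad dS=f_h\,d\nu,
\]
and extend $h$ and $f_h$ homogeneously, with degrees $1$ and $-N-1$. The surface area measure of a general convex body $Q$ is $S_Q$. For standard facts on convex bodies see \cite{s14}. The positive constants $c,C,\gamma$ may change from line to line, and $a\approx b$ means $cb\le a\le Cb$.

\section{a lemma on thin convex bodies}\label{thin}

We first recall the basic theory. A smooth body $K$ of positive curvature generates a classical solution, which contracts to a point after a finite lifetime $\tau(K)$ \cite{t85,ch85}. Classical solutions preserve inclusions. If $K_s$ is a solution, then so is $\Lambda K_{\Lambda^{-\kappa}s}$, and hence $\tau(\Lambda K)=\Lambda^\kappa\tau(K)$. For a classical solution that starts at $s=\tau$, the Harnack inequality \cite{ch91,a94} states that
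\begin{equation}\label{harnack}
s\mapsto(\tau-s)^\vartheta F(\nu,s)\quad\text{is nonincreasing.}
\end{equation}
If the solution vanishes at $s=0$, integration over $(0,s)$ gives
\begin{equation}\label{speed}
F(\nu,s)\le\frac{\diam K_\tau}{s}\left(\frac\tau{\tau-s}\right)^\vartheta .
\end{equation}
Any convex body lies between two homothetic smooth bodies whose ratio is close to $1$. By scaling and \eqref{speed}, their flows stay close. So every convex body generates a unique solution, this solution is a limit of classical ones, and the solution and its lifetime depend continuously and monotonically on the body (see also \cite{a00}). Letting $\tau\to\infty$ in \eqref{harnack} shows that \emph{the support function of an ancient solution is concave in $s$}.

Next we record the effect of a linear change of variables. Let $R,\tau>0$, let $0<D\le I$ be a diagonal $m\times m$ matrix, and put
\begin{equation}\label{normalize}
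T=R^{-1}\diag(I_k,D^{-1}),\qquad Q_s=TK_{\tau s}.
\end{equation}
Under $T$, the function $h(\nu)$ becomes $h(T\nu)$ and $f_h(\nu)$ becomes $(\det T)^2f_h(T\nu)$. Hence $Q_s$ solves
\begin{equation}\label{rho}
F^pf_h=\rho:=\frac\lambda{\det D}\left|(\nu_x,D^{-1}\nu_y)\right|^{-q},\qquad\lambda=\frac{\tau^pR^{1-p}}{R^N\det D}.
\end{equation}
All the facts above carry over to \eqref{rho}. Write $\nu$ as a positive multiple of $(\theta,D\zeta)$ with $(\theta,\zeta)\in\Sp^{k-1}\times\R^m$. The corresponding normal of $K_{\tau s}$ is parallel to $(\theta,\zeta)$, and
\begin{equation}\label{mu}
d\mu:=\rho\,d\nu=\lambda(1+|\zeta|^2)^{-\frac q2}(1+|D\zeta|^2)^{\frac{1-p}2}d\zeta\,d\theta .
\end{equation}
This density lies between $\lambda(1+|\zeta|^2)^{-q/2}$ and $\lambda(1+|\zeta|^2)^{-N/2}$. Both are integrable if $q>m$, that is, if $k>p-1$.

\begin{lemma}\label{frozen}
Let $k\ge1$ and $k>p-1$. Let $K$ be a convex body with $a_k\ge a_1/\Lambda$, and let $K'$ be any later slice of its flow. The following hold, with $\gamma=\gamma(n,p)$ and the other constants depending only on $n,p,\Lambda$.
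\begin{enumerate}
\item[(i)] $\tau(K)^p\approx a_1^{p-1}|K|$.
\item[(ii)] If $K\subset\{|y|\le\eps a_1\}$, then $\left|\left(K\cap\pi^{-1}(\pi K')\right)\setminus K'\right|\le C\eps^\gamma|K|$.
\item[(iii)] If moreover $B^k_{a_1/\Lambda}\subset\pi K'$, then $|(K')^0|\ge(1-C\eps^\gamma)|K^0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By approximation we may assume that the flow is classical. In coordinates along the axes of $K$, apply \eqref{normalize} with
\begin{equation}\label{john}
\tau=\tau(K),\qquad R=a_1,\qquad D=\diag(a_{k+1},\dots,a_N)/a_1 .
\end{equation}
Then $\diam Q_1\le C$ and $|Q_1|\ge c$. Let $G\subset\Sp^n$ be a Borel set. The points that leave $Q_s$ with normal in $G$ have volume
\begin{equation}\label{swept}
\int_0^1\!\!\int_GF\,dS\,ds\le C\mu(G)^{1/\max\{1,p\}}.
\end{equation}
For $p\ge1$ this is H\"older's inequality. For $p<1$ it follows from $F\,dS=F^{1-p}d\mu$ and \eqref{speed}. Taking $G=\Sp^n$ gives $\mu(\Sp^n)\ge c$. By \eqref{speed} at $s=1/2$, we also have $\mu(\Sp^n)=\int F^pdS\le C$. Thus $\lambda\approx1$ by \eqref{mu}, and this is (i).

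For (ii) we may assume that $\eps$ is small. Then the $k$ longest axes of $K$ make angles at most $C\eps$ with $\R^k\times\{0\}$. In particular $|\pi K|\approx a_1^k$, and $|K^x|\le C|K|a_1^{-k}$ by the Brunn-Minkowski inequality. So the points of $K$ with $x$ within $\sqrt\eps a_1$ of $\partial(\pi K')$ have volume at most $C\sqrt\eps|K|$. Any other point $(x,y)$ of the set in (ii) leaves the flow with a unit normal $\nu$ such that
\[
\nu_x\cdot x+\eps a_1\ge\nu\cdot(x,y)\ge h_{K'}(\nu)\ge\nu_x\cdot x+\sqrt\eps a_1|\nu_x|-\eps a_1 .
\]
Hence $|\nu_x|\le2\sqrt\eps$, which in the variables of \eqref{mu} implies $|\zeta|\ge c/\sqrt\eps$. These normals have $\mu$-measure at most $C\eps^\gamma$, and \eqref{swept} gives (ii).

For (iii), let $\varphi(x)=|K^x|$ and $\tilde\varphi(x)=|(K')^x|$. Their $N$-th roots are concave on their supports. Therefore $\tilde\varphi\le\varphi\le C\varphi(0)$, and both functions have Lipschitz constant at most $C\varphi(0)/a_1$ on $B^k_{a_1/(2\Lambda)}$. By (ii), the integral of $\varphi-\tilde\varphi$ over this ball is at most $C\eps^\gamma\varphi(0)a_1^k$. Thus $\varphi(0)-\tilde\varphi(0)\le C\eps^{\gamma/(k+1)}\varphi(0)$.
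\end{proof}

\section{proof of Theorem \ref{existence}}\label{exist}

\begin{proof}
For $k=N$ take the shrinking sphere. Let $k<N$, and consider the flow of $B^k_{2^i}\times\Omega$. Its slices are $O(k)$-invariant. Let $K$ be a slice with $\pi K=B^k_\varrho$ and $\varrho$ large. Then $a_k\approx a_1\approx\varrho$, and Lemma \ref{frozen} applies with $\eps=C/\varrho$.

Some later slice $K'$ has $\pi K'=B^k_{\varrho/2}$. Otherwise (ii) would give $|K'|\ge(2^{-N}-C\eps^\gamma)|K|$ up to extinction, contrary to (i) for $K'$. By (iii), this slice satisfies $|(K')^0|\ge(1-C\varrho^{-\gamma})|K^0|$.

Iterating, we find $l_0$ independent of $i$ and slices $K^{i,l}$, $l_0\le l\le i$, with
\[
\pi K^{i,l}=B^k_{2^l},\qquad|(K^{i,l})^0|\ge(1-C2^{-\gamma l})|\Omega|\ge\tfrac12|\Omega|.
\]
By (i), $\tau(K^{i,l})\approx2^{l/\beta}$. Along a subsequence of $i$, the slices $K^{i,l}$ converge for every $l$ to a convex body $K^{\infty,l}$. By continuous dependence, $K^{\infty,l}$ is a slice of the flow of $K^{\infty,l+1}$. These flows form an $O(k)$-invariant ancient solution in $\R^k\times\Omega$. Its radius tends to infinity and its central sections exhaust $\inte\Omega$. Hence it sweeps out $\R^k\times\Omega$, and $a_k\approx a_1$ for large $s$. Since $k\ge\lfloor p\rfloor$, condition \eqref{axes} holds.
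\end{proof}

\section{asymptotic behavior of $K_s$ at infinity}\label{infinity}

Let $K_s$ be as in Theorem \ref{liouville}, translated so that $0\in K_s$ for all $s$. Since $h$ is nonnegative and concave in $s$,
\begin{equation}\label{nested}
K_s\subset K_{\Lambda s}\subset\Lambda K_s\quad\text{for}\quad\Lambda\ge1 .
\end{equation}
Let $k$ be the largest index with $\liminf_{s\to\infty}a_k(K_s)/a_1(K_s)>0$. Then $k>p-1$. This is trivial if $p<2$ and follows from \eqref{axes} otherwise. Put $\eps(s)=a_{k+1}(K_s)/a_1(K_s)$, with $\eps\equiv0$ if $k=N$. Then $\liminf_{s\to\infty}\eps(s)=0$.

Take any $\tau_j\to\infty$ with $\eps(\tau_j)\to0$. Normalize $K_{\tau_js}$ by \eqref{normalize} and \eqref{john}, in coordinates along the axes of $K_{\tau_j}$. By \eqref{nested} and Lemma \ref{frozen}(i), along a subsequence $\lambda_j\to\lambda\in(0,\infty)$, and the normalized flows converge locally uniformly in $s\in(0,\infty)$ to a family of convex bodies $Q_s$. We call $Q_s$ a \emph{limit flow}. By approximation, its support function is also the limit of classical solutions $h^j$ of \eqref{rho}, with densities $\rho_j$ and with starting times tending to infinity. Put
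\[
P_s=\pi Q_s,\qquad W=\bigcup_sP_s,\qquad Q_\infty=\bigcup_sQ_s,\qquad\varphi(x)=|Q_\infty^x| .
\]
Let $F^+\le F^-$ be the right and left $s$-derivatives of the support function of $Q_s$.

\begin{lemma}\label{limit}
Every limit flow has the following properties.
\begin{enumerate}
\item[(a)] $P_s$ has inradius at least $c\diam P_s$, and $s^p\approx(\diam P_s)^{p-1}|Q_s|$.
\item[(b)] $Q_s=Q_\infty\cap\pi^{-1}P_s=\overline{Q_\infty}\cap\pi^{-1}P_s$. The function $\varphi^{1/N}$ is finite and concave on $W$. The recession cone of $\overline{Q_\infty}$ meets $\{x=0\}$ only at $0$, and it projects onto the recession cone of $\overline W$.
\item[(c)] Let $G\subset\Sp^{k-1}\cap\{F^+(\cdot,s)>0\}$ be a Borel set, and let $\hat G$ be the set of points of $\partial P_s$ that have a normal in $G$. Then
\[
\lambda c_0\int_G(F^-)^{-p}d\theta\le\int_{\hat G}\varphi\,d\mathcal H^{k-1}\le\lambda c_0\int_G(F^+)^{-p}d\theta .
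\]
\end{enumerate}
\end{lemma}

\begin{proof}
Up to rotations, $P_s\times\{0\}$ is the limit of $K_{\tau_js}/a_1(K_{\tau_j})$. So (a) follows from the choice of $k$ and Lemma \ref{frozen}(i).

For $s<s'$, Lemma \ref{frozen}(ii) shows that the convex bodies $Q_s\subset Q_{s'}\cap\pi^{-1}P_s$ have equal volume, so they coincide. In particular, the fibers of $\overline{Q_\infty}$ over $P_s$ are bounded. This and the Brunn-Minkowski inequality give (b).

By \eqref{harnack}, if $\nu_j\to\nu$, then all limit points of $h^j_s(\nu_j,s)$ lie in $[F^+(\nu,s),F^-(\nu,s)]$. The function $F^+$ is lower semicontinuous. The measures $(h^j_s)^{-p}\mu_j$ converge weakly to $S_{Q_s}$. Integrate them against a nonnegative continuous function supported in $\{F^+>0\}$, and apply Fatou's lemma in both directions to \eqref{mu}, where $D_j\to0$. On $\{F^+>0\}$ we obtain
\[
\lambda c_0(F^-)^{-p}d\theta\le S_{Q_s}\le\lambda c_0(F^+)^{-p}d\theta .
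\]
Finally, $S_{Q_s}(G)=\mathcal H^n(Q_s\cap\pi^{-1}\hat G)=\int_{\hat G}\varphi\,d\mathcal H^{k-1}$ by (b).
\end{proof}

Let $\mathcal P$ be the set of all families $(OP_s/\diam P_1)_{s>0}$, where $O\in O(k)$ and $P_s$ comes from a limit flow. A diagonal argument shows that $\mathcal P$ is compact under locally uniform convergence. It is invariant under the rescalings $P_s\mapsto P_{\tau s}/\diam P_\tau$, because $\eps(\tau\tau_j)\to0$ by \eqref{nested}.

The next lemma rules out a side of $P_s$ that never moves.

\begin{lemma}\label{entire}
For every limit flow, $W=\R^k$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Reduction to a cone.} The set $W$ is always unbounded. Otherwise $\varphi$ and $|Q_s|$ would be bounded, contrary to (a). Hence the subsequential limits of $P_{\tau s}/\diam P_\tau$ as $\tau\to\infty$ are members of $\mathcal P$ that lie in the recession cone of $\overline W$.

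Suppose that the lemma fails. Consider the pairs formed by a member of $\mathcal P$ and a closed convex cone $\mathcal C$ containing all its slices. By compactness, some pair minimizes $|\mathcal C\cap B^k_1|$. By the preceding remark, $\mathcal C\ne\R^k$, and for this pair the recession cone of $\overline W$ equals $\mathcal C$. So we have a limit flow with $\overline W=\mathcal C$.

There is a unit vector $e\in\inte\mathcal C$ with $\mathcal C\subset\{x\cdot e\ge0\}$. Indeed, otherwise some $v\neq0$ would be nonnegative on $\mathcal C$ and nonpositive on its dual cone. It would then belong to the dual cone, giving $|v|^2\le0$.

\textbf{Step 2: If $x_0\in P_1\cap e^\perp$, then every outer normal $\nu$ of $P_1$ at $x_0$ has $\nu\cdot e<0$.} This is clear for $k=1$. Let $k\ge2$ and suppose the contrary. The normal cone at $x_0$ contains $-e$. So it is not a ray, and it is not contained in the polar cone of $\mathcal C$. By Straszewicz's theorem, it has an exposed ray $\R_+\nu_0$ outside that polar cone. Choose a unit vector $v\in\inte\mathcal C$ with $\nu_0\cdot v>0$, and put
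\[
u(\xi)=h_{P_1-x_0}(\nu_0+\xi)\ge0,\qquad\xi\in v^\perp .
\]
In suitable coordinates, $\{u=0\}\setminus\{0\}$ is a nonempty subset of $\{\xi_1<0\}$. Fix $\delta>0$ such that it meets $\{\xi_1=-\delta\}$.

Let $Z$ be the orthogonal projection of $P_1-x_0$ to $v^\perp$. For $z\in\inte Z$, let $\omega(z)>0$ be the value of $\varphi$ at the point of $P_1\cap(x_0+z+\R v)$ that is farthest in the direction $v$. A positive concave function on a ray is nondecreasing, so $\varphi$ is nondecreasing in the direction $v$ on $\inte\mathcal C$. It follows that $\omega^{1/N}$ is concave. If $\nu\cdot v>0$, then $h_{P_s}(\nu)\to\infty$ as $s\to\infty$, and so $F^+(\nu,1)>0$. Hence (c) gives
\begin{equation}\label{ma}
\int_{\partial u(G)}\omega\,dz\approx|G|
\end{equation}
for Borel subsets $G$ of any fixed ball in $v^\perp$.

As $\eta\downarrow0$, the sets $\Sigma=\{u\le\eta(\xi_1+\delta)\}$ decrease to the compact set $\{u=0,\ \xi_1\ge-\delta\}$. So they are bounded for small $\eta$, and $b:=\max_\Sigma\xi_1\to0$. The function $u-\eta(\xi_1+\delta)$ vanishes on $\partial\Sigma$, equals $-\eta\delta$ at $0$, and is at least $-2\eta\delta$ in $\Sigma$. Let $\Sigma'$ be the dilate of $\Sigma$ by $1/2$ about its centroid, and let $z_0=\eta e_1$. With $^\circ$ denoting the polar body, convexity gives
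\[
z_0+\eta\delta\,\Sigma^\circ\subset\partial u(\Sigma)\subset Z,\qquad\partial u(\Sigma')\subset z_0+C\eta\delta(\Sigma-\Sigma)^\circ .
\]
The symmetric body $(\Sigma-\Sigma)^\circ$ lies in $\Sigma^\circ$. By the concavity of $\omega^{1/N}$, we get $\omega\ge2^{-N}\omega(z_0)$ on $z_0+\frac12\eta\delta\Sigma^\circ$, and $\omega\le C\omega(z_0)$ on $\partial u(\Sigma')$. Since $|\Sigma|\approx|\Sigma'|$, \eqref{ma} yields $|\Sigma^\circ|\le C|(\Sigma-\Sigma)^\circ|$.

On the other hand, $\Sigma^\circ$ contains the point $e_1/b$, whose norm with respect to the unit ball $(\Sigma-\Sigma)^\circ$ is at least $\delta/b$. Thus $|\Sigma^\circ|\ge c(\delta/b)|(\Sigma-\Sigma)^\circ|$. This is a contradiction for small $\eta$.

\textbf{Step 3: Reflection.} By Step 2, the vector $e$ points into $\inte P_1$ at each point of $P_1\cap e^\perp$. By compactness, there is $\ell>0$ such that $x+2\ell e\in P_1$ whenever $x\in P_1$ and $x\cdot e\le\ell$.

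By (b), $\overline{Q_\infty}$ has a recession direction $(e,y_e)$. Apply the shear $(x,y)\mapsto(x,y-(x\cdot e)y_e)$, which leaves $P_s$ unchanged and turns this direction into $(e,0)$. It replaces $\rho_j(\nu)$ by $\rho_j(\nu_x-(y_e\cdot\nu_y)e,\nu_y)$. This equals $(1+o(1))\rho_j(\nu)$ uniformly, since $D_j\to0$.

Let $^*$ denote reflection in the hyperplane $\{x\cdot e=\ell\}$, and let $h,h^*$ be the support functions of $Q_s,Q_s^*$. By (b), $Q_1\cap\{x\cdot e\le\ell\}\subset Q_1^*$. Hence $h\le h^*$ on the hemisphere $H=\{\nu_x\cdot e\le0\}$ at $s=1$. We claim that this persists for $s<1$. Fix $s_0\in(0,1)$, $X_0\in\inte Q^*_{s_0}$ and $\Lambda>1$, and put
\[
\tilde h^j(\nu,s)=X_0\cdot\nu+\Lambda\left(h^{j*}\left(\nu,1-\Lambda^{-2\kappa}(1-s)\right)-X_0\cdot\nu\right),\qquad s_0\le s\le1 .
\]
For large $j$ we have $\tilde h^j\ge h^{j*}+c(\Lambda-1)$. So $\tilde h^j>h^j$ on $H\times\{1\}$, and also on $\partial H\times[s_0,1]$, where $h^j=h^{j*}$. Moreover,
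\[
(\tilde h^j_s)^pf_{\tilde h^j}=(\Lambda^{-n-p}+o(1))\rho_j<(h^j_s)^pf_{h^j}.
\]
This excludes a first touching point, so $\tilde h^j>h^j$ on $H\times[s_0,1]$. Letting $j\to\infty$ and then $\Lambda\to1$ proves the claim.

At $\nu=(-e,0)$ the claim reads $h_{P_s}(e)\ge2\ell$ for all $s\le1$. By (a), $\bigcap_sP_s$ has interior. By (b), $|Q_s|$ is then bounded below as $s\to0$, which contradicts (a).
\end{proof}

\begin{lemma}\label{round}
For every limit flow there are $r_0>0$ and a linear map $M:\R^k\to\R^m$ such that
\[
Q_s=\left\{(x,Mx+y):|x|\le r_0s^\beta,\ y\in Q_1^0\right\}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{entire} and (b), the recession cone of $\overline{Q_\infty}$ is the graph of a linear map $M$, and $\varphi$ is constant. It remains to determine $P_s$. Its support function $h$ is nonnegative, concave and unbounded in $s$, so $h>0$ and $F^+>0$. By (c), for almost every $s$,
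\begin{equation}\label{reduced}
dS_{P_s}=c\,F^{-p}d\theta .
\end{equation}
Consider the scale invariant entropy
\[
\mathcal E(P_s)=\frac1{1-p}\log\left(\frac1{|\Sp^{k-1}|}\int_{\Sp^{k-1}}h^{1-p}d\theta\right)-\frac1k\log|P_s|,
\]
where the first term is the mean of $\log h$ if $p=1$. It is locally Lipschitz in $s$. We have $k|P_s|=\int h\,dS_{P_s}$, and $\frac d{ds}|P_s|=\int F\,dS_{P_s}$ for almost every $s$. Let $g=F/h$, and let $\langle\cdot\rangle$ be the mean with respect to $h^{1-p}d\theta$. By \eqref{reduced} and Chebyshev's correlation inequality,
\[
\frac d{ds}\mathcal E(P_s)=\langle g\rangle-\frac{\langle g\cdot g^{-p}\rangle}{\langle g^{-p}\rangle}\ge0,
\]
with equality only if $g$ is constant in $\theta$.

Thus, if the entropy of a member of $\mathcal P$ is constant, then $h^pdS_{P_s}$ is a multiple of $d\theta$ for almost every $s$. Such a body is a ball centered at $0$. This is obvious for $k=1$. For $k\ge2$ the body is smooth with positive curvature \cite{c90a,c90b}. It is then a shrinker in $\R^k$ for the power $1/p>1/(k+1)$, and all such shrinkers are round \cite{a03,bcd}.

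For a general member of $\mathcal P$, the entropy is monotone, and it is bounded because $\mathcal P$ is compact. So the subsequential limits of $P_{\tau s}/\diam P_\tau$ as $\tau\to0$ and as $\tau\to\infty$ have constant entropy, and they consist of centered balls. Hence $\mathcal E(P_s)$ has the same limit at both ends and is constant. Therefore $P_s=B^k_{r(s)}$. By \eqref{reduced}, $(r')^pr^{k-1}$ is constant, and $r(0+)=0$ by (a). This gives $r=r_0s^\beta$.
\end{proof}

We return to the solution itself. From now on put
\[
T_\tau(x,y)=(\tau^{-\beta}x,y),\qquad r(s)=r_1s^\beta .
\]
This is the normalization \eqref{normalize} with $R=\tau^\beta$ and $D=\tau^{-\beta}I$, for which $\lambda=1$. Note that \eqref{constants} says $|\Omega|(r')^pr^{k-1}=c_0$.

\begin{prop}\label{asymptotic}
After a rotation, $K_s$ sweeps out $\R^k\times\Omega$ for a convex body $\Omega$. As $\tau\to\infty$, $T_\tau K_{\tau s}\to B^k_{r(s)}\times\Omega$ locally uniformly in $s>0$, and
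\begin{equation}\label{product}
d_H\left(T_\tau K_\tau,\ \pi(T_\tau K_\tau)\times\Omega\right)\le C\tau^{-\gamma}.
\end{equation}
\end{prop}

\begin{proof}
Fix $\Lambda>1$. By Lemma \ref{round} and compactness, if $\tau$ is large and $\eps(\tau)$ is small, then $K_{\Lambda\tau}$ has diameter at least $c\Lambda^\beta a_1(K_\tau)$ and lies within $C\eps(\tau)a_1(K_\tau)$ of a $k$-plane. Here $c$ and $C$ do not depend on $\Lambda$. Taking $\Lambda$ large, we get $\eps(\Lambda\tau)\le\eps(\tau)/2$ for such $\tau$. Since $\liminf\eps=0$, iteration and \eqref{nested} give $\eps(\tau)\le C\tau^{-\gamma}$.

By \eqref{nested}, the span of the $k$ longest axes turns by at most $C\tau^{-\gamma}$ on $[\tau,2\tau]$. So it converges to a subspace, which we take to be $\R^k\times\{0\}$. With $R(\tau)=\frac12\diam K_\tau$, we conclude from Lemma \ref{round} that
\[
K_\tau\subset\{|y|\le C\tau^{-\gamma}R(\tau)\},\qquad R(\tau)^{-1}K_{\tau s}\to B^k_{s^\beta}\times\{0\}.
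\]
Lemma \ref{frozen}(iii) gives $|K_{2\tau}^0|\le(1+C\tau^{-\gamma})|K_\tau^0|$. Hence $\Omega:=\overline{\bigcup_\tau K_\tau^0}$ has finite volume and is a convex body, and $|\Omega\setminus K_\tau^0|\le C\tau^{-\gamma}$. The recession cone of the swept set contains $\R^k\times\{0\}$, so this set is $\R^k\times\Omega$. Thus $|K_\tau|\approx R(\tau)^k$, and $R(\tau)\approx\tau^\beta$ by Lemma \ref{frozen}(i).

Now let $\Lambda\ge1$ be arbitrary. The projection of $K_{\Lambda\tau}$ contains $B^k_{c(\Lambda\tau)^\beta}$. By convexity, $|K^x_{\Lambda\tau}|\ge(1-C\Lambda^{-\beta})|K_\tau^0|$ for $x\in\pi K_\tau$. Lemma \ref{frozen}(ii), with $K=K_{\Lambda\tau}$ and $K'=K_\tau$, then gives
\[
|(\pi K_\tau\times\Omega)\setminus K_\tau|\le C\left(\Lambda^{-\beta}+\tau^{-\gamma}\Lambda^{k\beta}\right)\tau^{k\beta}.
\]
Take $\Lambda$ to be a small power of $\tau$. For nested convex bodies with inradius bounded below and diameter bounded above, $d_H^N$ is at most a constant times the difference of the volumes. This proves \eqref{product}.

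So every subsequential limit of $T_\tau K_{\tau s}$ has the form $B^k_{r_0s^\beta}\times\Omega$. The proof of Lemma \ref{limit}(c) applies to this normalization, with $\lambda=1$, and shows that $r_0=r_1$.
\end{proof}

\section{proof of Theorem \ref{liouville}}\label{unique}

Only uniqueness remains. Translate so that $0\in\inte\Omega$; this does not affect Proposition \ref{asymptotic}. Put
\[
\bar h(\nu,s)=r(s)|\nu_x|+h_\Omega(\nu_y)>0 .
\]
Let $\eps_j\to0$. Let $h^j$ be any classical solutions of \eqref{rho}, with $\lambda=1$ and $D=\eps_jI$, that start at $s=2$ and converge to $\bar h$ locally uniformly on $\Sp^n\times(0,2]$. We often omit the index $j$. By \eqref{harnack},
\begin{equation}\label{Fconv}
F\to r'(s)|\nu_x|\quad\text{locally uniformly on }\Sp^n\times(0,2),\qquad F_s\le F\quad\text{for }s\le1 .
\end{equation}
The linearized operator is
\[
Lw=pF^{-1}w_s+\operatorname{tr}\left(A[h]^{-1}A[w]\right).
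\]
For each $j$ it is parabolic for decreasing $s$ and has smooth coefficients. So continuous data generate solutions, and the comparison principle holds. Time translation and scaling give the positive solutions
\begin{equation}\label{special}
F\qquad\text{and}\qquad h+\kappa(s_0-s)F\quad(s\le s_0).
\end{equation}
Let $Z$ be the second one with $s_0=2$. By \eqref{harnack} and \eqref{Fconv}, $h\le Z\le C$ on $\Sp^n\times[\sigma,2]$ for each $\sigma>0$. Finally, by the concavity of $\log$ and $\log\det$, any $\Phi$ with $\Phi_s>0$ and $A[\Phi]>0$ satisfies
\begin{equation}\label{concave}
L(\Phi-h)\ge\log\left(\Phi_s^pf_\Phi/\rho\right).
\end{equation}

We have no pointwise control of $A[h]$ as $j\to\infty$. Convexity alone, however, gives a Sobolev inequality adapted to $L$ (see \cite{tw} for related inequalities), and hence a De Giorgi lemma. Put
\[
\mathcal N(w,s)=\int w_+^2F^{-1}dS,\qquad\Gamma(u)=A[h]^{-1}(\nabla u,\nabla u).
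\]
We identify $\Sp^n$ with the boundary of the evolving body by the Gauss map. Then $dS$ is the area element. If $\mathrm{II}$ is the second fundamental form and $V$ is a tangent vector, the Cauchy-Schwarz inequality gives
\begin{equation}\label{cs}
|\partial_Vu|^2\le\mathrm{II}(V,V)\,\Gamma(u).
\end{equation}

\begin{lemma}\label{degiorgi}
Let $0<\sigma<s_1<s_0\le1$, let $j$ be large, and let $Lw=0$ for $s<s_0$. Then
\begin{equation}\label{energy}
\frac d{ds}\mathcal N(w,s)\ge c\int\Gamma(w_+/h)\,dS-C\mathcal N(w,s)\quad\text{on}\quad[\sigma,s_0).
\end{equation}
Moreover, for each $\delta>0$ there is $\eta>0$ such that, if $|w|\le2F$ and $\mathcal N(w,s_0)\le\eta$, then $w\le\delta$ on $\Sp^n\times[\sigma,s_1]$. The constants $c,C,\eta$ do not depend on $j$ or $w$.
\end{lemma}

\begin{proof}
Write $w=hu$. Since $\cof A[h]$ is divergence free,
\[
hf_h\operatorname{tr}\left(A[h]^{-1}A[w]\right)=\operatorname{div}\left(h^2\cof A[h]\,\nabla u\right)+nhuf_h .
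\]
Multiply $Lw=0$ by $w_+f_h$ and integrate. Using $F^{-1}f_h=\rho F^{-1-p}$, we get
\[
\frac d{ds}\mathcal N=\frac2p\int\left(h^2\Gamma(u_+)-nhu_+^2\right)dS-(1+p)\int w_+^2\frac{F_s}{F^2}\,dS .
\]
Together with \eqref{Fconv} and $h\approx1$, this gives \eqref{energy}.

The hypersurface is covered by a bounded number of graphs of convex functions $g$, with bounded slope, over cubes of fixed size. Along a coordinate line, $\int\mathrm{II}(\partial_i,\partial_i)dz_i\le\int g_{ii}\,dz_i\le C$. By \eqref{cs}, every Lipschitz function $v$ satisfies $\sup_{z_i}v^2\le C\int(v^2+\Gamma(v))dz_i$ on that line. The Gagliardo-Loomis-Whitney inequality now bounds $v^2$ in $L^{n/(n-1)}$, or in $L^\infty$ if $n=1$. In particular,
\begin{equation}\label{sobolev}
\|v\|^2_{L^{2N/n}(dS)}\le C\int\left(v^2+\Gamma(v)\right)dS .
\end{equation}

Choose $\ell>0$ with $2\ell Z\le\delta$, and put
\[
w_i=w-(2-2^{-i})\ell Z,\qquad u_i=(w_i)_+/h,
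\]
\[
t_i=s_1+2^{-i}(s_0-s_1),\qquad Y_i=\int_\sigma^{t_i}\!\!\int u_i^2\,dS\,ds .
\]
Then $Lw_i=0$. Where $w_i>0$ we have $2F\ge\ell Z$, so $\mathcal N(w_i,s)\approx\int u_i^2dS$, with constants that depend on $\ell$. By \eqref{energy}, $Y_0\le C\eta$ and
\[
\sup_{[\sigma,t_{i+1}]}\int u_i^2\,dS+\int_\sigma^{t_{i+1}}\!\!\int\Gamma(u_i)\,dS\,ds\le C2^iY_i .
\]
On $\{u_{i+1}>0\}$ we have $u_i\ge2^{-i-1}\ell$. H\"older's inequality and \eqref{sobolev} give
\[
Y_{i+1}\le C^{i+1}\int_\sigma^{t_{i+1}}\!\!\int u_i^{2+2/N}dS\,ds\le C^{i+1}Y_i^{1+1/N}.
\]
If $\eta$ is small, then $Y_i\to0$. Hence $w\le2\ell Z\le\delta$ on $[\sigma,s_1]$.
\end{proof}

The homogenized operator on $\Sp^{k-1}$ is
\[
\bar L\psi=\frac p{r'}\psi_s+\frac1r\left(\Delta\psi+(k-1)\psi\right).
\]
We extend functions $\psi(\theta,s)$ to $\R^N$ as $|\nu_x|\psi(\nu_x/|\nu_x|,s)$.

\begin{lemma}\label{homog}
Let $0<\sigma<s_0\le1$, and let $\psi$ be a smooth solution of $\bar L\psi=0$ on $\Sp^{k-1}\times[\sigma,s_0]$. Suppose that $Lw^j=0$, $|w^j|\le F$, and $w^j\to\psi$ uniformly on $\Sp^n\times\{s_0\}$. Then $w^j\to\psi$ uniformly on $\Sp^n\times[\sigma,s_0]$.
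\end{lemma}

\begin{proof}
Since $\Omega$ is convex, optimal transport provides a smooth convex corrector $\chi$ on $\R^m$ with
\[
\det D^2\chi=\frac{|\Omega|}{c_0}(1+|\zeta|^2)^{-\frac q2},\qquad D\chi(\R^m)=\inte\Omega ;
\]
see \cite{c92,cf}. The functions $\chi_j(\xi)=\eps_j\chi(\xi/\eps_j)$ converge locally uniformly to $h_\Omega$. Since $\chi_j(\xi)-\chi_j(0)\le\xi\cdot D\chi_j(\xi)\le h_\Omega(\xi)$, also $\chi_j-\xi\cdot D\chi_j\to0$ locally uniformly.

Fix $\delta_0>0$ and put $\tilde\psi=\psi+\delta_0/s$, so that $\bar L\tilde\psi<0$. For a small fixed $\eta>0$, the function $\phi=r-\eta\tilde\psi$ satisfies $\phi_s>0$, $A[\phi]>0$ and $|\Omega|\phi_s^p\det A[\phi]>c_0$ on $\Sp^{k-1}\times[\sigma,s_0]$.

We evaluate homogeneous functions at $\nu=(\theta,\xi)$ with $|\theta|=1$. For small $\delta>0$, let $\Phi$ be the $1$-homogeneous function with
\[
\Phi(\theta,\xi,s)=\phi(\theta,s)+(1-\delta)\chi_j(\xi).
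\]
At such a point, $f_\Phi$ is the determinant of $D^2\Phi$ restricted to $\theta^\perp\times\R^m$. This matrix is block diagonal, with blocks
\[
A[\phi]+(1-\delta)(\chi_j-\xi\cdot D\chi_j)I\qquad\text{and}\qquad(1-\delta)D^2\chi_j .
\]
Also $\det D^2\chi_j=|\Omega|\rho_j/c_0$. Hence, if $\delta$ is small, then for any $M$ and all large $j$ both blocks are positive and $\Phi_s^pf_\Phi\ge\rho_j$ on $\{|\xi|\le M\}\times[\sigma,s_0]$. By \eqref{concave}, the function $V=(h-\Phi)/\eta$ satisfies $LV\le0$ there. Furthermore,
\[
V\to\tilde\psi+\frac\delta\eta h_\Omega(\xi)\quad\text{as}\quad j\to\infty .
\]
For large $j$ we have $w^j\le V$ at $s=s_0$. If $M$ is large, the same holds on $|\xi|=M$, because $w^j\le F\to r'$ there. So $w^j\le V$ on the whole cylinder.

Let $j\to\infty$, then $\delta\to0$, and then $\delta_0\to0$. Argue in the same way for $-w^j$. This gives $w^j\to\psi$ uniformly for bounded $\xi$. The remaining unit normals have small $|\nu_x|$, and there both $w^j$ and $\psi$ are small by \eqref{Fconv}.
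\end{proof}

We measure a function at time $\sigma$ modulo the translations in $x$ and $s$:
\[
[w]_\sigma=\min_{c\in\R,\,z\in\R^k}\ \max_{\nu\in\Sp^n}\frac{\left|w(\nu,\sigma)-c|\nu_x|-z\cdot\nu_x\right|}{\bar h(\nu,\sigma)} .
\]
This is a seminorm. Put $\gamma_1=\beta(k+1-p)/p>0$.

\begin{lemma}\label{decay}
Let $0<\sigma\le s_*\le1$, $Lw^j=0$, and $|w^j|\le F$ at $s=s_*$. Then
\[
\limsup_{j\to\infty}\,[w^j]_\sigma\le\frac{C(n,p)}{s_*}\left(\frac\sigma{s_*}\right)^{\gamma_1}.
\]
\end{lemma}

\begin{proof}
By comparison, $|w^j|\le F$ for $s\le s_*$. This settles the case $\sigma>s_*/2$, so let $\sigma\le s_*/2$. Pass to a subsequence that realizes the upper limit. By \eqref{energy} for $\pm w^j$ and Fatou's lemma, there are $s_0\in(\frac34s_*,s_*)$ and a further subsequence along which $u^j=w^j/h$ satisfies $\int\Gamma(u^j)dS\le C$ at $s=s_0$. We first work at this time.

Let $\Omega'\Subset\inte\Omega$ be open and convex. Parametrize the part of the hypersurface over $\Omega'$ by $(\varrho_j(\theta,y)\theta,y)$, $(\theta,y)\in\Sp^{k-1}\times\Omega'$. By convexity, the normals converge uniformly to $(\theta,0)$ there, $\varrho_j\to r$ in $C^1$, and $\varrho_j$ is concave in $y$. Hence
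\[
\int\mathrm{II}(\partial_{y_i},\partial_{y_i})\,dy\,d\theta\le-\int\partial_{y_i}^2\varrho_j\,dy\,d\theta\to0 .
\]
The total mean curvature of the hypersurface is bounded. By \eqref{cs}, $u^j$ is bounded in $W^{1,1}(\Sp^{k-1}\times\Omega')$ and $D_yu^j\to0$ in $L^1$. So along a subsequence, $w^j/F$ converges in $L^2(\Sp^{k-1}\times\Omega')$, for every $\Omega'$, to a function $g(\theta)$ with $|g|\le1$. By \eqref{Fconv} and the weak continuity of surface area measures,
\[
\int F\,dS\to r'r^{k-1}|\Sp^{k-1}||\Omega| .
\]
Hence the rest of the hypersurface has arbitrarily small $F\,dS$-measure if $\Omega'$ and $j$ are large.

Given $\delta>0$, take $\eta$ from Lemma \ref{degiorgi} with $s_1=\frac23s_*$. Choose a smooth $\hat g$ close to $g$ in $L^2(\Sp^{k-1})$, with $|\hat g|\le1$. Let $\hat w^j$ solve $L\hat w^j=0$ with
\[
\hat w^j(\nu,s_0)=\hat g(\nu_x/|\nu_x|)\min\{F,r'|\nu_x|\}.
\]
By the above, we can arrange that $\mathcal N(\pm(w^j-\hat w^j),s_0)\le\eta$ for large $j$. Then $|w^j-\hat w^j|\le\delta$ at $s=\sigma$. By Lemma \ref{homog}, $\hat w^j\to\psi$, where $\bar L\psi=0$ and $\psi(\cdot,s_0)=r'(s_0)\hat g$.

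The component of $\psi$ in the spherical harmonics of degree $l$ is proportional to $s^{\beta(l-1)(l+k-1)/p}$. The degrees $0$ and $1$ do not contribute to $[\psi]_\sigma$, and for $l\ge2$ the exponent is at least $\beta+\gamma_1$. Since $\sigma/s_0\le2/3$, the $L^2$-$L^\infty$ bound for the heat equation on $\Sp^{k-1}$ gives
\[
[\psi]_\sigma\le C\frac{r'(s_0)}{r(\sigma)}\left(\frac\sigma{s_0}\right)^{\beta+\gamma_1}\le\frac C{s_*}\left(\frac\sigma{s_*}\right)^{\gamma_1}.
\]
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

We can now prove the main linear estimate. It is essential that its constant does not depend on $\sigma$.

\begin{prop}\label{linear}
There is $C_0=C_0(n,p,\Omega)$ with the following property. Let $\sigma=2^{-I}$, $I\in\mathbb N$. For all large $j$, every solution of $Lw=0$ with $|w(\nu,2)|\le a|\nu_x|+b$ on $\Sp^n$, where $a,b\ge0$, satisfies
\[
[w]_\sigma\le C_0\left(\sigma^{\gamma_1}a+b\right).
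\]
\end{prop}

\begin{proof}
Suppose that $|w|\le g_1+g_2$ at some time, with $g_1,g_2\ge0$ continuous. By truncation, $w$ is from then on the sum of two solutions that are initially bounded by $g_1$ and $g_2$. So it suffices to bound $\limsup_j[w^j]_\sigma$ for arbitrary sequences of solutions in the following two cases.

\textbf{Case 1: $|w|\le h$ at $s=2$.} Let $s_i=2^{-i}$ and $w_{-1}=w$. If $|w_{i-1}|\le h$ at $s_{i-1}$, then $|w_{i-1}|\le h+\kappa s_iF$ at $s_i$, by \eqref{special}. Split $w_{i-1}=w_i+v_i$, with $|w_i|\le h$ and $|v_i|\le\kappa s_iF$ at $s_i$. At time $\sigma$ we have $w=w_I+\sum_{i=0}^Iv_i$. By Lemma \ref{decay},
\[
\limsup_{j\to\infty}\,[w]_\sigma\le1+C\sum_{i=0}^I2^{-(I-i)\gamma_1}\le C .
\]

\textbf{Case 2: $|w|\le|\nu_x|$ at $s=2$.} By \eqref{concave}, the function $v=h(\nu,s)-h(\nu,s-\frac12)$ satisfies $Lv\le0$ on $[1,2]$. It converges uniformly to $(r(s)-r(s-\frac12))|\nu_x|$. Hence $|w|\le Cv+o(1)Z$ on $[1,2]$, and so $|w|\le CF+o(1)Z$ at $s=1$. Splitting $w$ accordingly and using Lemma \ref{decay}, we obtain $\limsup_j[w]_\sigma\le C\sigma^{\gamma_1}$.
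\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $K_s$ and $K'_s$ be two solutions as in the theorem that sweep out $\R^k\times\Omega$. For large $\tau$, put
\[
d(\tau)=\min_{z\in\R^k}d_H\left(T_\tau K_\tau,\ T_\tau K'_\tau+(z,0)\right).
\]
By Proposition \ref{asymptotic}, $d(\tau)\to0$, and the minimizers tend to $0$. Let $h$ and $h'$ be the support functions of $Q_s=T_\tau K_{\tau s}$ and $Q'_s=T_\tau K'_{\tau s}+(z_\tau,0)$, where $z_\tau\to0$ is chosen so that $d_H(Q_2,Q'_2)\le Cd(2\tau)$. By \eqref{product}, the function $w_0=(h'-h)(\cdot,2)$ satisfies both
\begin{equation}\label{two}
|w_0|\le Cd(2\tau)|\nu_x|+C\tau^{-\gamma}\qquad\text{and}\qquad|w_0|\le Cd(2\tau).
\end{equation}

We claim that there is $C_1=C_1(n,p,\Omega)$ such that, for each $\sigma=2^{-I}$ and all $\tau\ge\tau_0(\sigma)$,
\begin{equation}\label{step}
|w_0|\le a|\nu_x|+b\quad\text{implies}\quad d(\sigma\tau)\le C_1(\sigma^{\gamma_1}a+b).
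\end{equation}
Approximate $Q_2$ and $Q_2'$ within $1/\tau$ by smooth bodies of positive curvature. Let $h^\omega$, $0\le\omega\le1$, be the solutions of \eqref{rho} that start at $s=2$ from their Minkowski convex combinations. As $\tau\to\infty$, all these initial bodies lie between $(1-o(1))Q_2$ and $(1+o(1))Q_2$. By comparison, scaling and Proposition \ref{asymptotic}, $h^\omega\to\bar h$ locally uniformly on $\Sp^n\times(0,2]$. Proposition \ref{linear} holds along every sequence of such flows. Hence it holds for all of them once $\tau$ is large. Apply it to $\partial_\omega h^\omega$, integrate in $\omega$, and let the approximation error tend to zero. This gives
\[
\eta:=[h'-h]_\sigma\le C_0(\sigma^{\gamma_1}a+b).
\]

Let $c$ and $z$ realize this seminorm. Then $\eta,c\to0$ as $\tau\to\infty$. Put $\sigma'=\sigma+c/r'(\sigma)$. Since $h$ is concave in $s$ and converges to $\bar h$,
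\[
h(\nu,\sigma')=h(\nu,\sigma)+c|\nu_x|+o(|c|).
\]
So $Q'_\sigma-(z,0)$ lies between the two dilates of $Q_{\sigma'}$ by the factors $1\pm(2\eta+o(|c|))$. The bodies $Q'_\sigma$ and $Q_{\sigma'}$ have lifetimes $\sigma$ and $\sigma'$. Hence $|\sigma'-\sigma|\le C\sigma\eta+o(|c|)$, and therefore $|c|\le Cr(\sigma)\eta$ for large $\tau$. We obtain
\[
|h'-h-z\cdot\nu_x|\le C\eta\,\bar h\quad\text{at}\quad s=\sigma .
\]
The map $T_\sigma$ turns $\bar h(\cdot,\sigma)$ into $\bar h(\cdot,1)$. So $d(\sigma\tau)\le C\eta$, which proves \eqref{step}.

Use \eqref{step} with the first bound in \eqref{two} and a small fixed $\sigma$. With $\Lambda=2/\sigma$, we get $d(\tau)\le\frac12d(\Lambda\tau)+C\tau^{-\gamma}$ for large $\tau$. Since $d$ is bounded, iteration gives
\[
d(\tau)\le C\tau^{-\gamma}.
\]
Next use \eqref{step} with the second bound in \eqref{two}. For every $\Lambda=2/\sigma$ and all large $\tau$, it gives $d(\tau)\le C_2d(\Lambda\tau)$, where $C_2$ does not depend on $\Lambda$. Choose $\Lambda$ with $\Lambda^\gamma\ge2C_2$. Then
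\[
d(\tau)\le C_2^i\,d(\Lambda^i\tau)\le C2^{-i}\tau^{-\gamma}\to0\quad\text{as}\quad i\to\infty .
\]
So for every large $\tau$, the body $K'_\tau$ is a translate of $K_\tau$ along $\R^k$. By uniqueness of the flow, the same translation works for all $s\le\tau$. It is therefore independent of $\tau$.
\end{proof}

\section{proof of Corollary \ref{classical} and Remark \ref{sharp}}\label{last}

\begin{proof}[Proof of Corollary \ref{classical}]
By Theorem \ref{liouville}, it suffices to show that a classical solution cannot have $p<k<N$. Suppose that it does. Since it moves strictly inward, $K_s\subset\R^k\times\inte\Omega$ for all $s$.

Some ball inside $\Omega$ touches $\partial\Omega$. So we can choose coordinates $y=(y',y_m)$ with $0\in\partial\Omega$, and constants $M,\delta>0$, such that $\{M|y'|^2\le y_m\le2\delta\}\subset\inte\Omega\cup\{0\}$. Put
\[
v(x,y',s)=M|y'|^2+c\,s^{-\frac p{k-p}}|x|^{\frac{2k}{k-p}},\qquad\mathcal B_s=\{v\le y_m\le\delta\}.
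\]
Since $k>p$, a small $c>0$ gives $(-v_s)^p>\det D^2v$ for $x\ne0$. At $x=0$ the matrix $D^2v$ is singular.

On $\mathcal B_s$ we have $|x|\le Cs^{p/(2k)}=o(s^\beta)$. Let $0<\eta\le\delta$. By \eqref{asymp}, $\mathcal B_s+\eta e_N\subset\inte K_s$ for all sufficiently large $s$. Also by \eqref{asymp}, the top face of $\mathcal B_s+\eta e_N$ lies in $\inte K_s$ for all $s\ge s_0$, where $s_0$ does not depend on $\eta$.

Suppose that a first contact occurs at some $s\ge s_0$. Near the contact point, $\partial K_s$ is a graph $y_m=u$, and at that point $0<D^2u\le D^2v$ and $-u_s\ge-v_s$. In particular $x\neq0$. But the flow equation gives
\[
(-u_s)^p=(1+|Du|^2)^{-\frac q2}\det D^2u\le\det D^2v<(-v_s)^p,
\]
a contradiction. Letting $\eta\to0$, we get $0\in K_{s_0}$. This is impossible, because $0\in\partial\Omega$.
\end{proof}

\begin{proof}[Proof of Remark \ref{sharp}]
Let $l=\lfloor p\rfloor-1$, so that $1\le l\le n$. Consider the flow of the ellipsoid with semi-axes $i$ on $\R^l$ and $1$ on $\R^{N-l}$. It is $O(l)\times O(N-l)$-invariant, and it shrinks to a round point \cite{a03,agn,bcd}. So there is a first moment at which its width along $\R^l$ is twice its width along $\R^{N-l}$. Rescale the flow so that this slice has diameter $1$. Its lifetime is then comparable to $1$.

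Let $\tau_i$ be the total lifetime of the rescaled flow. By \eqref{harnack}, $\diam K_s\le C(1+s)$ for $s\le\tau_i$. The initial diameter is at least $ci$, so $\tau_i\to\infty$. A subsequence converges to an $O(l)\times O(N-l)$-invariant ancient solution whose width ratio is at least $2$ for all large $s$. In particular $a_l\approx a_1$.

If this solution were on the list of Theorem \ref{liouville}, then $K_s/\diam K_s$ would converge to a ball in a subspace of dimension $k>l$. But an invariant ball with width ratio at least $2$ lies in $\R^l$. So the solution is not on the list.
\end{proof}

\end{document}
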